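# Simultaneous Approximation in Many Degrees and the Wirsing–Schmidt Conjecture

Claude

*Autonomous unpublished manuscript*

## Abstract

We study approximation to a real number $\xi$ by algebraic numbers of degree $n$ and by algebraic integers of degree $n+1$. Following H. Davenport and W. M. Schmidt, we pass to the dual problem of rational approximation to $\xi,\dots,\xi^n$. We prove that the real numbers for which this point is singular in infinitely many degrees form a set of Hausdorff dimension zero. Returning to the original problem, we deduce that every real number outside this set satisfies the Wirsing–Schmidt conjecture, with the exact exponent $n+1$, in every sufficiently large degree $n$. The same exponent holds for algebraic integers of degree $n+1$, and for roots of integer polynomials whose coefficients in degree $>n$ are prescribed.

# 1. Introduction

## 1.1 Approximation by algebraic numbers

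The *height* $H(P)$ of a polynomial is the maximum norm of its coefficient vector. The height $H(\alpha)$ of an algebraic number is that of its minimal polynomial in $\mathbb Z[T]$. For a transcendental real number $\xi$, let $w_n^*(\xi)$ be the supremum of all $w$ such that $|\xi-\alpha|\le H(\alpha)^{-w-1}$ for infinitely many $\alpha$ of degree at most $n$.

In 1961, E. Wirsing [20] proved that $w_n^*(\xi)\ge (n+1)/2$ and asked whether $w_n^*(\xi)\ge n$. W. M. Schmidt [19] conjectured more precisely that
$$|\xi-\alpha|\le c\,H(\alpha)^{-n-1}\tag{1.1}$$
has infinitely many solutions of degree at most $n$, for some $c=c(\xi,n)$. H. Davenport and W. M. Schmidt [8] proved this for $n=2$. For larger $n$, D. Badziahin and J. Schleischitz [1] obtained $w_n^*(\xi)\ge n/\sqrt3$, and A. Poëls [16] obtained $w_n^*(\xi)\ge n/(2-\log 2)\approx0.765\,n$.

## 1.2 Approximation by algebraic integers

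In 1969, H. Davenport and W. M. Schmidt [9] related approximation by algebraic integers of degree $n+1$ to the system
$$|x_0|\le X,\qquad \max_{1\le l\le n}|x_l-x_0\xi^l|\le cX^{-\lambda}.\tag{1.2}$$
If (1.2) has no non-zero integer solution for some arbitrarily large $X$, their method gives the exponent $1+1/\lambda$. For a general transcendental $\xi$ they reached about $n/2$. A. Poëls and D. Roy [17] improved this by a term of order $\sqrt n$.

The value suggested by Dirichlet's theorem is $n+1$, but it can fail. D. Roy [18] showed that the optimal exponent for $n=2$ is $(3+\sqrt5)/2$. D. Zelo [21] extended the duality to roots of polynomials $F$ with $\deg(F-R)\le n$, where $R\in\mathbb Z[T]$ is fixed. He also showed that Roy's exponent remains optimal for $n=2$ when $R$ has degree $3$ or $4$.

## 1.3 Simultaneous approximation in many degrees

We say that $\xi\in\mathbb R$ is *singular in degree $n$* if, for $\lambda=1/n$ and every $c>0$, the system (1.2) has a non-zero integer solution for all large $X$.

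For each $n$, these numbers form a null set for Lebesgue measure (Y. Bugeaud [5]) and for a class of regular fractal measures (D. Kleinbock and B. Weiss [14]). In the whole space $\mathbb R^n$ with $n\ge2$, singular points have Hausdorff dimension $n^2/(n+1)$ (see [7]). For recent constructions of singular points on plane curves, see N. Moshchevitin [15].

In Chapter 2 we show that few numbers are singular in many widely separated degrees.

**Theorem 1.3.1.** *For each $\sigma>0$ there is an integer $J$ with the following property. If $n_1\ge J$ and $n_{j+1}\ge 30^{n_j+1}$ for $1\le j<J$, then the real numbers that are singular in each of the degrees $n_1,\dots,n_J$ form a set of Hausdorff dimension at most $\sigma$.*

Every infinite set of degrees contains such a sequence, and there are countably many such sequences. This gives the next statement.

**Theorem 1.3.2.** *The real numbers that are singular in infinitely many degrees form a set of Hausdorff dimension zero.*

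In Chapter 3 we deduce our main application by duality.

**Theorem 1.3.3.** *There is a set $\mathcal E\subset\mathbb R$ of Hausdorff dimension zero such that, for every $\xi\notin\mathcal E$ and every $n\ge n_0(\xi)$, the following statements hold.*

*(i) For some $c=c(\xi,n)$, inequality (1.1) has infinitely many solutions in real algebraic numbers of degree exactly $n$.*

*(ii) The same is true for real algebraic integers of degree exactly $n+1$.*

*(iii) For each $R\in\mathbb Z[T]$, infinitely many $F\in\mathbb Z[T]$ with $\deg(F-R)\le n$ have a real root $\alpha$ with $|\xi-\alpha|\le c(\xi,n,R)\,H(F)^{-n-1}$.*

This statement has the same shape as the theorem of M. Einsiedler, A. Katok and E. Lindenstrauss [10] on Littlewood's conjecture. It does not settle the Wirsing–Schmidt conjecture itself, since $\mathcal E$ may contain transcendental numbers and $n_0$ depends on $\xi$. We do not treat $p$-adic numbers.

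The main tool is Proposition 2.2.5. It says that the short vectors of many lattices of widely separated dimensions cannot all vary substantially with a common parameter. The number of lattices required does not depend on their dimensions. Its proof uses the determinant method of E. Bombieri and J. Pila [3] and several devices from the theorems of Roth and Schmidt [19].

In §2.3 we apply this tool to lattices that are far from balanced, using the multiplication of polynomials. In §2.4 we treat lattices that are only slightly unbalanced, using J. Bourgain's projection theorem [4]. A porosity argument combines the two cases in §2.5.

# 2. Simultaneous approximation in many degrees

## 2.1 General setting

The constants implied by $O$, $\ll$ and $\asymp$ may depend on the dimensions and on the fixed parameters. They never depend on the lattices, the points, or the variables $\eta,L,\ell,d,t$.

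Let $\Lambda$ be a lattice in an $N$-dimensional real space, equipped with the maximum norm in some coordinates. We write $\mu_1\le\dots\le\mu_N$ for the **logarithms** of its successive minima. A subspace $U$ is *rational* if it is spanned by points of $\Lambda$. In that case $\operatorname{cv}(U)$ denotes the logarithm of the covolume of $U\cap\Lambda$. We put $\bar\mu=\operatorname{cv}(\Lambda\otimes\mathbb R)/N$.

By Minkowski's theorem, $\sum\mu_i=N\bar\mu+O(1)$. By Mahler's theorem, the dual lattice has logarithmic minima $-\mu_{N+1-i}+O(1)$. Define the *defect*
$$\ell=N\max_{0<r<N}\Big(\frac{\mu_{r+1}+\dots+\mu_N}{N-r}-\frac{\mu_1+\dots+\mu_r}{r}\Big).$$
It changes by $O(1)$ under duality. Writing $\kappa=r/N$, we have
$$N|\mu_i-\bar\mu|\le \ell+O(1),\qquad \ell\le N(\mu_N-\mu_1),\tag{2.1}$$
$$\sum_{i\le r}(\bar\mu-\mu_i)\le\kappa(1-\kappa)\ell+O(1).\tag{2.2}$$
Equality holds in (2.2), up to $O(1)$, for an index $r$ that attains the maximum defining $\ell$.

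The usual estimate for the number of lattice points in a ball reads
$$\log\#\{v\in\Lambda:\|v\|\le e^{\bar\mu+x/N}\}=\max_{0\le r\le N}\Big(\frac{rx}N+\sum_{i\le r}(\bar\mu-\mu_i)\Big)+O(1).\tag{2.3}$$
Also, doubling a symmetric convex body multiplies its number of lattice points by $O(1)$.

Let $E_N$ be the space of real polynomials of degree $<N$, with the lattice of integer polynomials. For $\xi\in[0,1]$ and $d,t\ge0$, put
$$\|P\|_{\xi,d,t}=\max\Big\{e^{d+t}|P(\xi)|,\ e^t|P'(\xi)|,\ \max_{i\ge2}|P^{(i)}(\xi)|/i!\Big\}.$$
Here $N\bar\mu=d+2t$. Moreover $H(P)\ll\|P\|_{\xi,d,t}$ and $\|QP\|_{\xi,d,t}\ll H(Q)\|P\|_{\xi,d,t}$. We denote the defect by $\ell_N(\xi,d,t)$.

The norm dual to $\|\cdot\|_{\xi,L,0}$ is comparable to $\max\{e^{-L}|x_0|,\max_l|x_l-x_0\xi^l|\}$. Therefore
$$\xi\text{ is singular in degree }N-1\iff \lim_{L\to\infty}\ell_N(\xi,L,0)=\infty.\tag{2.4}$$
Singularity is invariant under integer translations, so we work in $[0,1]$.

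We need Davenport's lemma in the form given by J.-H. Evertse [11].

**Lemma 2.1.1.** *Let $L_1,\dots,L_N$ be independent linear forms on $\mathbb R^N$. Let $v_1,\dots,v_N$ be independent vectors with $|L_k(v_i)|\le e^{\mu_i}$, where $\mu_1\le\dots\le\mu_N$. After a permutation of the forms, there are vectors $w_i\in v_i+\mathbb Zv_1+\dots+\mathbb Zv_{i-1}$ with $|L_k(w_i)|\ll e^{\mu_{\min(i,k)}}$ for all $i,k$.*

*Proof.* Let $V$ be the span of $v_1,\dots,v_{N-1}$. Renumber the forms so that $L_N=\sum_{k<N}\alpha_kL_k$ on $V$, with $|\alpha_k|\le1$. Induction gives $w_1,\dots,w_{N-1}$, and the relation bounds $L_N(w_i)$.

Take $u\in V$ with $L_k(u)=L_k(v_N)$ for $k<N$. Then $|L_N(u)|\ll e^{\mu_N}$. Round the coordinates of $u$ in the basis $(w_i)$ to integers, obtaining $u'$, and put $w_N=v_N-u'$. ∎

## 2.2 A determinant argument

Let $\mathbb k$ be an algebraically closed field of characteristic $0$ or $>N$. Differentiation identifies the space of forms of degree $N$ on $\mathbb k^N$ with the dual of $\operatorname{Sym}^N\mathbb k^N$. For $Y\subset\mathbb k^N$, put
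$$I(Y,a)=\{F:\ \deg F=N,\ F\text{ homogeneous},\ \partial_v^aF=0\text{ for all }v\in Y\}\cup\{0\}.$$
If $V$ is a subspace, the annihilator of $I(V,a)$ is $V^a\operatorname{Sym}^{N-a}\mathbb k^N$. The *relative dimension* of a subspace is its dimension divided by that of the ambient space.

Choose a monomial of degree $N$ in $N$ variables uniformly at random. Its total degree in $y$ given variables has a beta-binomial distribution, with
$$\text{mean } y\quad\text{and variance}\quad 2y(N-y)/(N+1)\le 2y.\tag{2.5}$$

**Lemma 2.2.1.** *If $Y$ is a closed algebraic set of dimension at least $y>a$, then $I(Y,a)$ has relative dimension at most $2N/(y-a)^2$.*

*Proof.* Some projection $\pi$ onto $y$ coordinates is dominant on $Y$. Consider the ideal of $\operatorname{Sym}\mathbb k^N$ generated by the powers $v^a$ with $v\in Y$. Take leading forms for the total degree in these $y$ variables. The resulting ideal contains all $\pi(v)^a$, and these span $\operatorname{Sym}^a\mathbb k^y$.

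Hence $\dim I(Y,a)$ is at most the number of monomials of degree $N$ whose degree in these variables is less than $a$. Now apply (2.5) and Chebyshev's inequality. ∎

The next lemma plays the role of Roth's lemma. The differentiation argument is of the kind used in G. Faltings' product theorem [12].

**Lemma 2.2.2.** *Let $\Psi$ be a space of forms of degree $N$ on $\mathbb C^N$, with $\dim\Psi\le M$. There is a family of $O_N(1)$ subspaces of $\Psi$ such that, for each subspace $V\subset\mathbb C^N$ and each $a$ with $1\le a<N-M$, some member $\Psi'$ satisfies*
$$\Psi\cap I(V,a)\subset\Psi'\subset I(V,a+M).$$

*Proof.* Put $\Psi_b(v)=\{F\in\Psi:\partial_v^bF=0\}$. This space increases with $b$. For given $b$ and $m$, the set of $v$ with $\dim\Psi_b(v)=\dim\Psi_{b+1}(v)=m$ is locally closed. By Bézout's theorem it has $O_N(1)$ irreducible components.

Let $v(z)$ be a holomorphic curve in this set, and let $F(z)\in\Psi_b(v(z))$ be holomorphic. Differentiate $\partial_v^bF=0$ in $z$ and then apply $\partial_v$. This gives $\partial_v^{b+1}F'=0$, so $F'\in\Psi_{b+1}(v)=\Psi_b(v)$. Thus $\Psi_b(v)$ is constant on each component. These constant values form our family.

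For each $v\in V$ there is $b\in[a,a+M]$ with $\Psi_b(v)=\Psi_{b+1}(v)$. Some member $\Psi'$ arises in this way from a Zariski dense set of $v\in V$. It satisfies both inclusions. ∎

**Lemma 2.2.3.** *Let $q$ be a prime, large in terms of $N$. Let $Y\subset\overline{\mathbb F}_q^{\,N}$ have dimension at most $y$ and be defined by equations of degree at most $N$. Let $(V_s)_{s\in S}$ be a finite family of $r$-dimensional subspaces, defined over $\mathbb F_q$ and contained in $Y$. Then some subspace of dimension at most $y$ contains $V_s$ for $\gg q^{r-y}|S|$ indices $s$.*

*Proof.* Put $Y_0=Y$, and let $Y_{i+1}$ be the singular locus of the reduced variety $Y_i$. Each $Y_i$ has total degree $O_N(1)$.

For each $s$, take the largest $i$ with $V_s\subset Y_i$. Then $V_s\cap Y_{i+1}$ has $O(q^{r-1})$ points over $\mathbb F_q$. So at least $q^r/2$ rational points $v$ of $V_s$ lie in $Y_i\setminus Y_{i+1}$. At each such point, $V_s$ is contained in the tangent space $T_vY_i$. This space has dimension at most $y$ and depends only on $v$.

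Since $Y$ has $O(q^y)$ rational points, the box principle completes the proof. ∎

**Definition 2.2.4.** Let $S\subset[-1,1]$ be finite. A *$(C,\eta)$-system of dimension $N$ on $S$* consists of a lattice $\Lambda\subset\mathbb R^N$ and norms
$$\|v\|_s=\|D\exp(sZ)v\|_\infty\qquad(s\in S)$$
subject to the following conditions:

- $Z$ is a real matrix of operator norm at most $N$;
- $D=\operatorname{diag}(e^{b_0},e^{b_1},1,\dots,1)$ with $0\le b_0,b_1\le\eta$;
- $\|v\|_\infty\ge1$ for each non-zero $v\in\Lambda$;
- the last minimum for $\|\cdot\|_s$ satisfies $\mu_N(s)\le C\eta/N$, for each $s\in S$.

We write $V_s(h)$ for the span of all $v\in\Lambda$ with $\|v\|_s\le e^h$.

A sequence $(N_j)$ is *sparse* if $N_{j+1}\ge5^{N_j}$ for all $j$. It is *very sparse* if $N_{j+1}\ge30^{N_j}$ for all $j$.

**Proposition 2.2.5.** *For each $C\ge1$ and $0<\epsilon<1$ there is an integer $J$ with the following property. Let $N_1,\dots,N_J$ be sparse with $N_1\ge J$, and let $\eta$ be large in terms of these data. For each $j$, let a $(C,\eta)$-system of dimension $N_j$ on $S$ and a real number $h_j$ be given.*

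*Then there are an index $j$, a number $h\in[h_j,h_j+\epsilon\eta/N_j]$, a subset $S'\subset S$ with $|S'|\ge e^{-\epsilon\eta}|S|$, and a rational subspace $U$, such that in the $j$-th system*
$$V_s(h)\subset U\quad\text{and}\quad\dim U\le\dim V_s(h)+\epsilon N_j\qquad(s\in S').$$

*Proof.* Put $\gamma=1/\lceil100C/\epsilon^2\rceil$, $\delta=\epsilon\gamma^2/4$ and $k=\lceil8J/\epsilon\rceil$. We take $J$ large in terms of $C$ and $\epsilon$. In particular, we require
$$k\,e^{-\delta^2J/24}\le\delta/2.\tag{2.6}$$
Suppose that the conclusion fails. We omit the index $j$ when considering a single system.

*Step 1: normalization.* All $\mu_i(s)$ lie in $[-N,C\eta/N]$. Put $g=\epsilon\gamma\eta/N$, and divide $(h_j,h_j+\epsilon\eta/N]$ into $1/\gamma$ intervals $(h,h+g]$. For each $s$, one of these contains at most $\gamma N$ of the $\mu_i(s)$. Apply also Lemma 2.1.1 to vectors attaining the minima and to the coordinates of $D\exp(sZ)v$.

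We pass to a subset of $S$ of proportion at least $e^{-\epsilon\eta/3}\eta^{-O(1)}$, and keep the name $S$. We can arrange that $S$ has diameter at most $e^{-\epsilon\eta/3}$ and that, in each system, the following data do not depend on $s$:

- the chosen number $h$;
- the dimension $r$ of $V_s:=V_s(h)$;
- the integer parts of the $\mu_i(s)$;
- the permutation in Lemma 2.1.1.

We have $0<r<(1-\epsilon)N$. Otherwise $U=0$ or $U=\mathbb R^N$ would satisfy the conclusion.

*Step 2: one system.* We claim that, if $S'\subset S$ has $|S'|\gg|S|$ and $1\le a\le r+4\gamma N$, then
$$I=\bigcap_{s\in S'}I(V_s,a)\quad\text{has relative dimension at most }\frac2{\gamma^2N}.\tag{2.7}$$

Suppose not. Choose a prime $q$ with $\log q=4C\eta/(\epsilon N)+O(1)$. Use a basis of $\Lambda$ as coordinates. Reduce modulo $q$ the lattices of all integer points of $I$ and of each $V_s$. The reductions $\bar I$ and $\bar V_s$ have the same dimensions as $I$ and $V_s$.

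The set $Y=\{v:\partial_v^a\bar I=0\}$ contains $\bar V_s$ for each $s\in S'$. By Lemma 2.2.1, its dimension is less than $y=r+\lceil5\gamma N\rceil$. By Lemma 2.2.3, there is a subset $S''\subset S'$ with
$$|S''|\gg q^{-6\gamma N}|S|\gg e^{-\epsilon\eta/4}|S|$$
whose spaces $\bar V_s$ lie in a common space of dimension at most $y$.

Put $U=\sum_{s\in S''}V_s$. Choose a basis of $U$ among the vectors attaining the first $r$ minima for $s\in S''$. These vectors have $\|v\|_\infty\ll e^{C\eta/N}$, so they generate a lattice of covolume $\ll e^{C\eta}$. Its index in $U\cap\Lambda$ is at least $q^{\dim U-y}$, and $U\cap\Lambda$ has covolume $\gg1$. Therefore
$$\dim U\le y+\frac{C\eta+O(1)}{\log q}\le r+\epsilon N.$$
Thus $S''$ and $U$ satisfy the conclusion of the proposition. This contradiction proves (2.7).

*Step 3: all systems.* Put $a_j=r_j+\lceil2\gamma N_j\rceil$ and
$$\mathcal T_j=\bigotimes_{i\le j}\operatorname{Sym}^{N_i}\mathbb C^{N_i},\qquad \mathcal A_j(s)=\bigotimes_{i\le j}V_{i,s}^{a_i}\operatorname{Sym}^{N_i-a_i}\mathbb C^{N_i}.$$
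For $S'\subset S$, let $\mathcal A_j(S')=\sum_{s\in S'}\mathcal A_j(s)$. By sparseness,
$$M:=\dim\mathcal T_{j-1}\le4^{N_1+\dots+N_{j-1}}\le\gamma N_j.$$

Let $G$ be a linear form on $\mathcal T_j$ that vanishes on $\mathcal A_j(S')$. View it as a map from $\mathcal T_{j-1}$ to forms of degree $N_j$, with image $\Psi$. For $s\in S'$, it maps $\mathcal A_{j-1}(s)$ into $\Psi\cap I(V_{j,s},a_j)$.

By Lemma 2.2.2, the same space $\Psi'$ serves all $s$ in a subset $S''$ with $|S''|\gg|S'|$. Hence $G$ maps $\mathcal A_{j-1}(S'')$ into $\bigcap_{s\in S''}I(V_{j,s},a_j+M)$. This property persists when $S''$ is made smaller. We may therefore arrange it for each $G$ in a basis of the annihilator of $\mathcal A_j(S')$, still with $|S''|\gg|S'|$. This gives
$$\mathcal A_j(S')\supset\mathcal A_{j-1}(S'')\otimes\Big(\bigcap_{s\in S''}I(V_{j,s},a_j+M)\Big)^{\perp}.$$
By (2.7) and induction on $j$, the relative dimension of $\mathcal A_J(S)$ is at least
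$$\prod_j\Big(1-\frac2{\gamma^2N_j}\Big)\ge1-\frac\gamma4.\tag{2.8}$$

*Step 4: rescaling.* Fix $s_0\in S$ and write $\mu_i=\mu_i(s_0)$. Let $\mu_i^*$ be the point of $[-g,0]$ nearest to $\mu_i-h-g$. Then $\mu_i^*$ is non-decreasing in $i$, and $\mu_i^*-\mu_i$ is non-increasing.

Let $A$ be the diagonal matrix that multiplies the $i$-th coordinate, in the order given by Lemma 2.1.1, by $e^{\mu_i^*-\mu_i}$. The vectors $w_i(s)$ of that lemma satisfy
$$\|AD\exp(sZ)w_i(s)\|_\infty\ll e^{\mu_i^*}.$$

Replace $\Lambda$ by $A\exp(s_0Z)\Lambda$, replace $Z$ by $AZA^{-1}$, and replace $s$ by $s-s_0$. We keep the notation. Each system now has the following properties.

(a) For each $s$, there are $N$ independent lattice vectors with $\|w_i(s)\|_s\ll1$. The first $r$ span $V_s$ and have norm $\ll e^{-g}$.

(b) The logarithm of the covolume of $\Lambda$ is at least $-(r+\gamma N)g-b_0-b_1-O(1)$.

(c) $\|sZ\|\ll e^{C\eta/N-\epsilon\eta/3}\le e^{-\epsilon\eta/4}$.

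*Step 5: the determinant.* Give $\mathcal T_J$ its monomial basis, and let $m$ be its dimension. The matrices $Z$ induce an operator $\mathbf Z$ by the Leibniz rule. The matrices $D$ induce a diagonal operator $\mathbf D$ with entries $e^\nu\ge1$.

For a random monomial, $\nu$ is a sum of $J$ independent non-negative variables. By (2.5), each has second moment at most $12\eta^2$, and the mean of $\nu$ is $\bar\nu=\sum_j(b_{j,0}+b_{j,1})\le2J\eta$.

Put $\nu_0=\max(\bar\nu-\delta J\eta,0)$, and let $B$ be the span of the monomials with $\nu<\nu_0$. Chernoff's argument, with $e^{-x}\le1-x+x^2/2$ for $x\ge0$, shows that $B$ has relative dimension at most $e^{-\delta^2J/24}$. By (2.6), the space $B'=\sum_{i<k}\mathbf Z^iB$ has relative dimension at most $\delta/2$.

Suppose that $\|\mathbf D\exp(s\mathbf Z)u\|_\infty\le1$ for some $s\in S$. Then $u$ is bounded, and $\exp(s\mathbf Z)u$ is within $e^{-\nu_0}$ of a bounded vector of $B$. By (c), truncating the series $\exp(-s\mathbf Z)$ after $k$ terms makes an error $O(e^{-2J\eta})$. So $u$ is within $O(e^{-\nu_0})$ of $B'$. It follows that any $m$ such vectors, for arbitrary values of $s$, have determinant
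$$\ll e^{-(1-\delta/2)m\nu_0}.$$

Put $\Gamma=\sum_ja_jg_j\le J\epsilon\gamma\eta$. By (2.8) and (a), we can choose a basis of $\mathcal T_J$ consisting of tensor products of monomials in the $w_i(s)$, each for some $s$, with these bounds:

- every basis vector has $\|\mathbf D\exp(s\mathbf Z)u\|_\infty\ll1$;
- at least $(1-\gamma/4)m$ of them have $\|\mathbf D\exp(s\mathbf Z)u\|_\infty\ll e^{-\Gamma}$.

Its determinant $\Delta$ therefore satisfies
$$\frac{\log|\Delta|}m\le-\Big(1-\frac\gamma4\Big)\Gamma-\Big(1-\frac\delta2\Big)\nu_0+O(1)\le-\Gamma-\bar\nu+3\delta J\eta+O(1).$$

On the other hand, this basis lies in the lattice $\bigotimes_j\operatorname{Sym}^{N_j}\Lambda_j$, whose covolume is $\prod_j\operatorname{covol}(\Lambda_j)^m$. So (b) gives
$$\frac{\log|\Delta|}m\ge-\sum_j(r_j+\gamma N_j)g_j-\bar\nu-O(1)\ge-\Gamma-\bar\nu+4\delta J\eta-O(1).$$
These bounds are incompatible for large $\eta$. ∎

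## 2.3 Constraints on large defects

For a positive integer $L$, let
$$\mathcal R_L=\{(d,t)\in\mathbb Z^2:\ |d-L|\le L/2,\ 0\le t\le L/2\}.$$
We write $W=d+2t$, so that $L/2\le W\le5L/2$ on $\mathcal R_L$.

Fix $0<\sigma<1$ and put $\tau=3/\sigma$. We consider numbers $\xi\in[0,1]$ such that
$$|G(\xi)|\gg H(G)^{-\tau\deg G}\tag{2.9}$$
for all non-zero $G\in\mathbb Z[T]$ up to a given degree.

V. I. Bernik [2] proved the following. For $w\ge g$, the numbers with $|G(\xi)|<H(G)^{-w}$ for infinitely many $G\in\mathbb Z[T]$ of degree at most $g$ form a set of Hausdorff dimension $(g+1)/(w+1)$. Hence (2.9) holds outside a set of dimension at most $2/\tau<\sigma$. By splitting the remaining numbers into countably many sets, we may take the constant in (2.9) to be fixed.

**Lemma 2.3.1.** *Let $U\subset E_N$ be a rational subspace containing $G$ and $TG$, with $G\ne0$. Then*
$$\operatorname{cv}_{\xi,d,t}(U)\ge W+\operatorname{cv}_{\xi,0,0}(U)+2\log\frac{|G(\xi)|}{H(G)}-O(1).$$

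*Proof.* Let $\omega$ be the exterior product of a basis of the integer points of $U$, written in Taylor coordinates at $\xi$. Put $\phi(P,Q)=P(\xi)Q'(\xi)-P'(\xi)Q(\xi)$.

The coordinates of the contraction of $\omega$ with $\phi$ are coordinates of $\omega$ that receive the weight $e^W$. The Euclidean norm of this contraction is $|\omega|$ times the norm of the restriction of $\phi$ to $U$. Finally, $\phi(G,TG)=G(\xi)^2$. ∎

The next lemma uses the shifted linear forms of H. Davenport and W. M. Schmidt [9].

**Lemma 2.3.2.** *Assume (2.9). Let $1\le k\le N/(8\tau)$ and $M=N-k+1$. If the last minimum $\mu_N$ of $E_N$ is sufficiently large, then $E_M$ has a rational subspace $U$ with*
$$\dim U=M-k,\qquad \operatorname{cv}_{\xi,d,t}(U)\le W-k\mu_N+O(1).$$
*In particular, $\mu_N\le9\tau W/N+O(1)$ whenever $N\ge72\tau$.*

*Proof.* There is a non-zero integral linear form $x$ on $E_N$ with $|x(P)|\ll e^{-\mu_N}\|P\|_{\xi,d,t}$. The forms $x_i(P)=x(T^iP)$ on $E_M$, for $0\le i<k$, satisfy the same estimate.

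Let $g\le k$ be maximal such that $x_0,\dots,x_{g-1}$ are independent. Their common kernel $U$ has $\operatorname{cv}(U)\le W-g\mu_N+O(1)$. We show that $g=k$.

If $g=0$, then $x$ vanishes on $1$ and $T$. Take $i$ with $x(T^i)\ne0$, and subtract from $T^i$ its tangent line at $\xi$. The result has bounded norm, so $\mu_N\le O(1)$. This is excluded.

If $0<g<k$, a dependence relation gives a primitive polynomial $G\in\mathbb Z[T]$ of degree $g$ with $x(GE_M)=0$. Then $U\supset GE_{M-g}$, and the dimensions are equal. For monic $Q$, the Euclidean norm of $GQ$ is at least the Mahler measure of $G$. Gauss's lemma and Gram–Schmidt orthogonalization therefore give
$$\operatorname{cv}_{\xi,0,0}(U)\ge(M-g)\log H(G)-O(1).$$
Since $M-g\ge2\tau g+2$, Lemma 2.3.1 and (2.9) give $\operatorname{cv}_{\xi,d,t}(U)\ge W-O(1)$. Again $\mu_N\le O(1)$, which is excluded.

For the last assertion, take $k=\lfloor N/(8\tau)\rfloor$ and use $\operatorname{cv}(U)\ge-O(1)$. ∎

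**Lemma 2.3.3.** *Assume (2.9). Let $P\in E_N$ be a non-zero integer polynomial whose roots are all at distance at least $e^{-y}$ from $\xi$, where $y\ge1$. Then*
$$\log|P(\xi)|\ge-\tau\sqrt{yN(\log H(P)+O(1))}-O(1).$$

*Proof.* Let $G$ be an irreducible factor of $P$ of degree $g\ge1$, and put $h=\log H(G)$. We claim that $\log|G(\xi)|\ge-\tau\sqrt{ygh}-O(1)$. If $gh\le y$, this follows from (2.9).

Otherwise, order the roots $\alpha_i$ of $G$ by increasing distance from $\xi$, and put $x_i=\log^+(1/|\xi-\alpha_i|)\le y$. The discriminant is a non-zero integer, and $|\alpha_i-\alpha_j|\le2|\xi-\alpha_j|$ for $i<j$. Hence $\sum(i-1)x_i\le gh+O(1)$. With $k=\lceil\sqrt{gh/y}\,\rceil$, we get
$$-\log|G(\xi)|\le\sum x_i\le ky+gh/k+O(1)\le3\sqrt{ygh}+O(1).$$
This proves the claim. Now sum over the factors, using the Cauchy–Schwarz inequality and the fact that heights are multiplicative up to bounded factors. ∎

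**Proposition 2.3.4.** *For $0<\sigma,\delta<1$ there is an integer $J_1$ with the following property. Let $N_1,\dots,N_{J_1}$ be very sparse, with $N_1\ge J_1$. Consider the numbers $\xi\in[0,1]$ such that, for infinitely many $L$,*
$$\max_{(d,t)\in\mathcal R_L}\ell_{N_j}(\xi,d,t)\ge\delta L\qquad(1\le j\le J_1).\tag{2.10}$$
*They form a set of Hausdorff dimension at most $\sigma$.*

*Proof.* We may assume (2.9), with a fixed constant, up to degree $2N_{J_1}$. Put
$$c=\frac{\delta^2}{3000\,\tau},\qquad\delta'=\Big(\frac c{8\tau}\Big)^2,\qquad\epsilon=\min\Big\{\frac{\sigma\delta'}4,\frac{c^2}{100\,\tau}\Big\}.$$
We take $J_1$ large in terms of $\sigma$ and $\delta$, and then $L$ large.

Suppose that $\ell_N(\xi,d,t)\ge\delta L$, where $N=N_j$ and $(d,t)\in\mathcal R_L$. We first find $M\in[N/2,N]$ and a non-zero integer polynomial $P\in E_M$ with
$$\log\|P\|_{\xi,d,t}\le(1-4c)W/M.\tag{2.11}$$
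Put $\delta_1=\delta/6$. By (2.1), either $N\mu_1\le(1-\delta_1)W$ or $N\mu_N\ge(1+\delta_1)W$. In the first case we take $M=N$. In the second, we apply Lemma 2.3.2 with $k=\lfloor\delta_1N/(8\tau)\rfloor=\theta N$. Minkowski's theorem gives $P$ with
$$M\log\|P\|_{\xi,d,t}\le\frac{(1-\theta)(1-\theta-\delta_1\theta)}{1-2\theta}W+O(1)\le\Big(1-\frac{\delta_1^2}{18\tau}\Big)W+O(1).$$
This proves (2.11).

It suffices to show that each $e^{-\delta'L}$-separated set $S$ of numbers satisfying (2.10), with the same triple $(d,t,M)$ for each $j$, has at most $e^{\sigma\delta'L}$ elements. Indeed, there are only $L^{O(1)}$ choices of triples, and summing the resulting covers over $L$ gives the dimension bound.

Suppose that $S$ is larger. For each $j$, put $m=\lfloor cM\rfloor$ and $N'=M+m-1$. The numbers $N'_j$ form a sparse sequence. By Lemma 2.3.2, the norms $\|\cdot\|_{\xi,d,t}$ on $E_{N'}$ form a $(12\tau,2L)$-system on $S$, with $Z=d/dT$.

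Apply Proposition 2.2.5, to as many of these systems as it requires, with $h_j=(1-3c)W/N'$. We obtain an index $j$, a number $h\le(1-2c)W/N'$, a subspace $U$, and a subset $S'$ with $|S'|\ge e^{\sigma\delta'L/2}$.

Fix a point of $S'$, and let $P$ be its polynomial from (2.11). At that point, the polynomials $T^iP$ with $i<m$ have norm at most $e^h$. So $PE_m\subset U$. Since $|S'|>M$, we can choose $\xi\in S'$ at distance at least $\frac12e^{-\delta'L}$ from every root of $P$. Put
$$U'=V_\xi(h)+PE_m\subset U.$$

By Lemma 2.3.2, $E_m$ is spanned by integer polynomials $Q$ with $\log\|Q\|_{\xi,d,t}\le9\tau W/m+O(1)$. A basis of $V_\xi(h)$ consisting of lattice vectors of norm at most $e^h$ extends to a basis of $U'$ by adding at most $\epsilon N'$ products $PQ$. Thus
$$\operatorname{cv}_{\xi,d,t}(U')\le(1-2c)W+\epsilon N'\Big(\frac WM+\frac{9\tau W}m\Big)+O(1)\le(1-c)W.$$

On the other hand, Lemma 2.3.3 gives $\log|P(\xi)|\ge-2\tau\sqrt{\delta'}\,W=-cW/4$. By Lemma 2.3.1,
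$$\operatorname{cv}_{\xi,d,t}(U')\ge W-cW/2-2W/M-O(1)>(1-c)W.$$
This is a contradiction. ∎

## 2.4 Constraints on small defects

### A consequence of the projection theorem

Let $\mathcal N_\delta(A)$ be the least number of balls of radius $\delta$ covering $A$, and put $p_x(u_0,u_1)=u_0+xu_1$. We use J. Bourgain's theorem [4], in the planar case of W. He's formulation [13, Theorem 1].

**Theorem 2.4.1.** *Let $0<\gamma,\theta<1/2$. There is $\epsilon_0>0$ such that the following holds for all $\kappa\in[\gamma,1-\gamma]$ and all small $\delta>0$. Let $A\subset[-1,1]^2$ satisfy $\mathcal N_\delta(A)\ge\delta^{-2\kappa+\epsilon_0}$, and let $X\subset[-1,1]$ be finite and non-empty. Suppose that*
$$\mathcal N_\delta(A\cap Q)\le\delta^{-\epsilon_0}\rho^\gamma\mathcal N_\delta(A),\qquad|X\cap I|\le\rho^{\theta/2}|X|$$
*for all squares $Q$ of side $\rho$ and all intervals $I$ of length $\rho$, with $\delta\le\rho\le1$. Then $\mathcal N_\delta(p_xA)\ge\delta^{-\kappa-\epsilon_0}$ for some $x\in X$.*

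The cited statement is for a fixed $\kappa$. After decreasing $\epsilon_0$ it holds for all nearby values, and compactness gives the form above.

For $v=(v_0,\dots,v_{N-1})\in\mathbb R^N$ and real $s,d,t$, put
$$|v|_{s,d,t}=\max\{e^{d+t}|v_0+sv_1|,\ e^t|v_1|,\ |v_2|,\dots,|v_{N-1}|\}.$$

**Lemma 2.4.2.** *For $0<\gamma,\theta<1/2$ there is $\beta>0$ such that the following holds for every $N$ and every $\eta\ge\eta_0(N,\gamma,\theta)$. Let $\Gamma\subset\mathbb R^N$ be a discrete subgroup, let $d,t,R,\Phi_0\in\mathbb R$, and let $\kappa\in[\gamma,1-\gamma]$. Let $S$ be an $e^{-d}$-separated subset of an interval of length $e^{\eta-d}$. Put*
$$\Phi_s(y,z)=\log\#\{v\in\Gamma:|v|_{s,d-y,t+z}\le e^R\}.$$
*Suppose that, for all $s\in S$ and $0\le z\le y\le\eta$,*
$$\Phi_s(0,0)\ge\Phi_0-\beta\eta,\qquad\Phi_s(y,z)\le\Phi_0+\kappa(y-2z)+\beta\eta.$$
*Then $|S|\le e^{\theta\eta}$.*

*Proof.* Put $\beta=\theta\epsilon_0/20$, and suppose that $|S|>e^{\theta\eta}$. Among closed intervals $I$ of length $e^{y-d}$ with $0\le y\le\eta$, choose one that maximizes $|S\cap I|e^{-\theta y/2}$. Then $2e^y\ge|S\cap I|\ge e^{\theta\eta/2}$, so $y\ge\theta\eta/3$.

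Fix $s_0\in S\cap I$. Put $\delta=e^{-y}$ and $X=\{(s-s_0)e^{d-y}:s\in S\cap I\}$. By maximality, $X$ satisfies the hypothesis of Theorem 2.4.1. In particular, its diameter is at least $1/2$. Define
$$\pi(v)=e^{t-R}\big(e^{d-y}(v_0+s_0v_1),\,v_1\big),\qquad A=\pi\{v\in\Gamma:|v|_{s_0,d-y,t}\le e^R\}.$$

For a symmetric convex body $\mathcal C$ and a linear map $f$ to $\mathbb R$ or $\mathbb R^2$, we have
$$\mathcal N_\rho(f(\Gamma\cap\mathcal C))\asymp\frac{|\Gamma\cap\mathcal C|}{|\Gamma\cap\mathcal C_\rho|},\qquad\text{where }\ \mathcal C_\rho=\mathcal C\cap\{\|f\|_\infty\le\rho\}.$$
Indeed, points lying over one ball have their differences in $2\mathcal C_\rho$. Points with $3\rho$-separated images give disjoint translates of $\Gamma\cap\mathcal C_\rho$ inside $2\mathcal C$.

Write $\Phi=\Phi_{s_0}$. For $x\in X$, and for a square $Q$ of side $e^{-z}$ with $0\le z\le y$, this formula gives
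$$\mathcal N_\delta(A)\asymp e^{\Phi(y,0)-\Phi(y,y)},\qquad \mathcal N_\delta(A\cap Q)\ll e^{\Phi(y,z)-\Phi(y,y)},$$
$$\mathcal N_\delta(p_xA)\ll e^{\Phi(y,0)-\Phi_0+\beta\eta}.$$
Taking $x,x'\in X$ with $|x-x'|\ge1/2$, we also have $\mathcal N_\delta(A)\ll\mathcal N_\delta(p_xA)\mathcal N_\delta(p_{x'}A)$. Therefore
$$\Phi(y,0)\ge2\Phi_0-\Phi(y,y)-2\beta\eta-O(1)\ge\Phi_0+\kappa y-3\beta\eta-O(1).$$
It follows that
$$\mathcal N_\delta(A)\gg\delta^{-2\kappa}e^{-4\beta\eta},\qquad\frac{\mathcal N_\delta(A\cap Q)}{\mathcal N_\delta(A)}\ll e^{-2\kappa z+4\beta\eta},\qquad\mathcal N_\delta(p_xA)\ll\delta^{-\kappa}e^{2\beta\eta}.$$
Since $4\beta\eta\le\frac35\epsilon_0y$, this contradicts Theorem 2.4.1. ∎

### Peaks

For the rest of this chapter, fix $0<\sigma<1/100$ and put $\gamma=\sigma^2/200$. Let $\beta$ be given by Lemma 2.4.2 with $\theta=\sigma/10$. Put $\epsilon=\min(\beta,\gamma)/10$. Let $K\ge1/\epsilon$ be a constant, to be chosen in §2.5.

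**Definition 2.4.3.** A number $\xi\in[0,1]$ has a *peak* at $(d,t)\in\mathbb Z^2$ in dimension $N$, of *size* $\ell=\ell_N(\xi,d,t)$, if $0\le t\le\ell/\epsilon$, $\ 20K\ell\le d$, and
$$\ell_N(\xi,d-y,t+z)\le\ell+\epsilon y\quad\text{for all integers }0\le z\le y\le2K\ell.$$
The *type* of the peak is $(N,d,t,\lfloor\mu_1\rfloor,\dots,\lfloor\mu_N\rfloor)$.

A set is *thin on $[a,b]$* if each of its $e^{-b}$-separated subsets of diameter at most $e^{-a}$ has at most $e^{\sigma(b-a)/2}$ elements.

Peaks of the same type have the same size up to $O(1)$. For given $N$ and $d$, and $X\ge2$, the peaks of size at most $X$ have $X^{O(1)}$ possible types.

Let $S$ be an $e^{-d}$-separated set of diameter at most $e^{-a}$ whose points have peaks of the same type, with $0\le d-a\le2K\ell$. Fix $\xi_0\in S$, use Taylor coordinates at $\xi_0$, and label $\xi\in S$ by $s=\xi-\xi_0$. Consider the triangle of parameters
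$$(d',t')=(d-y,t+z),\qquad 0\le z\le y\le d-a.$$
On this triangle, $d'+t'\le2a$ and $t'\le a$. So Taylor's formula gives $\|\cdot\|_{\xi,d',t'}\asymp|\cdot|_{s,d',t'}$. From now on we use the latter norms. Their defect is at most $\ell+\epsilon y+O(1)$.

This situation is preserved by duality. Indeed, in the coordinates $(x_1,-x_0,x_2,\dots)$, the dual of $|\cdot|_{s,d,t}$ is comparable to $|\cdot|_{s,d,-d-t}$. The triangle at $(d,t)$ becomes the triangle at $(d,-d-t)$, with $z$ replaced by $y-z$. The arguments below hold for every real $t$, so we may pass to the dual lattice whenever we wish.

Let $\bar\mu$ refer to $(d,t)$. At $(d-y,t+z)$, the corresponding mean is $\bar\mu-(y-2z)/N$. By (2.1), every non-zero lattice vector satisfies
$$\log|v|_{s,d-y,t+z}\ge\bar\mu-\frac{y-2z+\ell+\epsilon y}N-O(1).\tag{2.12}$$
By (2.2), (2.3) and the inequality $\kappa u-\kappa^2\ell\le u^2/(4\ell)$, we have
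$$\log\#\{v:|v|_{s,d-y,t+z}\le e^{\bar\mu+x/N}\}\le\frac{(x+y-2z+\ell)^2}{4\ell}+\epsilon y+O(1).\tag{2.13}$$
We also have $|v|_{0,a,t}\le2|v|_{s,d,t}$ for each $s\in S$.

Finally, for a fixed non-zero lattice vector $v$ and $x\ge-\ell$,
$$\#\{s\in S:|v|_{s,d,t}\ll e^{\bar\mu+x/N}\}\ll e^{2(\ell+x)}.\tag{2.14}$$
To see this, take two such points $s,s'$ at distance $e^{y-d}$. Subtraction gives $e^{t+y}|v_1|\ll e^{\bar\mu+x/N}$, hence $|v|_{s,d-y,t+y}\ll e^{\bar\mu+x/N}$. Then (2.12) yields $(1-\epsilon)y\le\ell+x+O(1)$, and (2.14) follows.

Our first estimate concerns a single dimension and a short interval.

**Proposition 2.4.4.** *For each type of peak of sufficiently large size $\ell$, there is an integer $\eta$ with $\epsilon\ell/2\le\eta\le\ell$ such that the set of numbers having a peak of this type is thin on $[d-\eta,d]$.*

*Proof.* Choose $r$ for which (2.2) is an equality up to $O(1)$, and put $\kappa=r/N$. By duality, we may assume that $\kappa\le1/2$. In each case below, let $S$ be as above, with $a=d-\eta$.

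*Case 1: $\kappa<\gamma$.* Take $\eta=\lfloor\sigma\ell/8\rfloor$ and $x=-(1-\kappa)\ell$. For each $s$, a shortest non-zero lattice vector $v_s$ has $|v_s|_{s,d,t}\ll e^{\bar\mu+x/N}$.

Estimate (2.13) for the norm $|\cdot|_{0,a,t}$ bounds the number of different vectors $v_s$. Estimate (2.14) bounds the number of $s$ for each vector. Together they give
$$\log|S|\le\frac{(\kappa\ell+\eta)^2}{4\ell}+\epsilon\eta+2\gamma\ell+O(1)\le\frac{\sigma\eta}4.$$

*Case 2: $\gamma\le\kappa\le1/2$.* Take $\eta=\lfloor\epsilon\ell\rfloor$ and $x=(2\kappa-1)\ell$. Use the notation of Lemma 2.4.2 for the whole lattice, with $R=\bar\mu+x/N$. By (2.3) and (2.13),
$$\Phi_s(0,0)\ge\kappa^2\ell-O(1),\qquad\Phi_s(y,z)\le\kappa^2\ell+\kappa(y-2z)+2\epsilon\eta+O(1).$$
The lemma gives $|S|\le e^{\sigma\eta/10}$. ∎

With many dimensions, we obtain thinness on an interval much longer than the sizes of the peaks.

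**Proposition 2.4.5.** *There is an integer $J_0=J_0(\sigma,K)$ with the following property. Let $N_1,\dots,N_{J_0}$ be sparse with $N_1\ge J_0$, and let $\eta=b-a$ be sufficiently large. For each $j$, fix a type of peak in dimension $N_j$ with $b\le d_j\le b+\eta$. Then the set of numbers having peaks of all these types, with sizes in $[\eta/K,\epsilon\eta]$, is thin on $[a,b]$.*

*Proof.* Suppose that this set has an $e^{-b}$-separated subset $S$ of diameter at most $e^{-a}$, with $|S|>e^{\sigma\eta/2}$. Use the same base point $\xi_0\in S$ in all dimensions.

For each $j$, we have $\mu_N-\mu_1\ge\ell/N$. So a median of the $\mu_i$ is at distance at least $\ell/(2N)$ from one of the two extremes. After passing to the dual if necessary, we may assume that at most $N/2$ of the $\mu_i$ are at most $\mu_1+\ell/(3N)$.

Use the coordinates $(e^{a+t}v_0,e^tv_1,v_2,\dots)$ and the parameter $e^as\in[-1,1]$. The norms $|\cdot|_{s,d,t}$ then have the form of Definition 2.2.4, with $b_0=d-a\le2\eta$ and $b_1=0$. By (2.1) and (2.12), their last minimum exceeds the first minimum of $|\cdot|_{0,a,t}$ by a factor of at most $e^{3\eta/N}$. After a homothety, they therefore form a $(2,2\eta)$-system.

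Apply Proposition 2.2.5, with $1/(8K)$ in place of $\epsilon$ and with $h_j=\max_s\mu_1(s)$. The resulting $h$ satisfies $\mu_1\le h\le\mu_1+\ell/(4N)+O(1)$. We thus obtain an index $j$, a subset $S'$ with $|S'|\ge e^{\sigma\eta/3}$, and a rational subspace $U$ such that, for $s\in S'$,
$$V_s(h)\subset U,\qquad1\le\dim V_s(h)\le N/2,\qquad\dim U\le\dim V_s(h)+\epsilon N.$$
Undo the homothety. Put $\kappa=\dim U/N$, and let $\Gamma$ be the group of lattice points of $U$.

*Case 1: $\kappa<\gamma$.* For $s\in S'$, a shortest vector $v_s$ lies in $\Gamma$ and has $|v_s|_{0,a,t}\le2|v_s|_{s,d,t}\ll e^{\bar\mu}$. By (2.12), the group $\Gamma$ has $\ll e^{3\gamma\eta}$ such vectors. By (2.14), each belongs to $\ll e^{2\epsilon\eta}$ values of $s$. So $|S'|\ll e^{(3\gamma+2\epsilon)\eta}$, a contradiction.

*Case 2: $\gamma\le\kappa\le1/2+\epsilon$.* Use the notation of Lemma 2.4.2 for $\Gamma$, with $R=\bar\mu+3\eta/N$. Counting only the points of $V_s(h)$ gives
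$$\Phi_s(0,0)\ge(\kappa-\epsilon)(3-\epsilon)\eta-O(1)\ge3\kappa\eta-5\epsilon\eta.$$
The bound (2.12) for the first minimum gives, for $0\le z\le y\le d-a$,
$$\Phi_s(y,z)\le\kappa(3\eta+y-2z+3\epsilon\eta)+O(1).$$
The lemma, with $d-a\in[\eta,2\eta]$ in place of $\eta$, yields $|S'|\le e^{\sigma\eta/5}$. This is again a contradiction. ∎

## 2.5 A covering of the set of scales

*Proof of Theorem 1.3.1.* It suffices to prove the bound $14\sigma$. Keep the constants of §2.4, and put
$$B=\frac2{\sigma\epsilon^2},\qquad m=\Big\lceil\frac8{\sigma\epsilon^2}\Big\rceil,\qquad K=\frac{3B}{\sigma\epsilon},\qquad\delta=\frac1{40K}.$$
Let $J_0$ and $J_1$ be given by Propositions 2.4.5 and 2.3.4. Put $J=J_1+2mJ_0$. The numbers $N_j=n_j+1$ form a very sparse sequence.

For integers $0\le a<b$, let $\mathcal X_{a,b}$ be the union of all the thin sets that Propositions 2.4.4 and 2.4.5 attach to $[a,b]$, using any of the dimensions $N_j$. There are $(b-a)^{O(1)}$ of these sets.

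Hence there is $\eta_0$ with the following property. If $b-a\ge\eta_0$, the part of $\mathcal X_{a,b}$ in any interval of length $e^{-a}$ can be covered by at most $e^{\sigma(b-a)}$ intervals of length $e^{-b}$. We also take $\eta_0$ large in terms of $\sigma$. We call $[a,b]$ a *window for $\xi$* if $b-a\ge\eta_0$ and $\xi\in\mathcal X_{a,b}$.

Let $\xi\in[0,1]$ be singular in all the degrees $n_j$. By Proposition 2.3.4, after discarding a set of dimension at most $\sigma$, we may assume the following. For each large $L$, at least $2mJ_0$ indices $j$ satisfy $\ell_{N_j}(\xi,d,t)<\delta L$ throughout $\mathcal R_L$.

*Step 1: peaks near $L$.* For such an index $j$, we proceed as in Ekeland's variational principle. Choose $(d_j,t_j)\in\mathcal R_L$ to maximize
$$\ell_{N_j}(\xi,d,t)-\epsilon\max(|d-L|,t),$$
and let $\ell_j$ be the defect at this point. Comparison with $(L,0)$ gives
$$\ell_j\ge\ell_{N_j}(\xi,L,0),\qquad\max(|d_j-L|,t_j)\le\ell_j/\epsilon\le K\ell_j\le L/40.$$
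So the points $(d_j-y,t_j+z)$ of Definition 2.4.3 lie in $\mathcal R_L$. By maximality, $\xi$ has a peak at $(d_j,t_j)$. By (2.4), its size tends to infinity with $L$.

Distribute the sizes $\ell_j$ among the intervals $[B^i,B^{i+1})$. There are two cases.

(a) Some interval $[\lambda/B,\lambda)$ contains $J_0$ of the sizes. Put $b=L-\lceil\lambda/\epsilon\rceil$ and $\eta=\lceil2\lambda/(\sigma\epsilon)\rceil$. Proposition 2.4.5 shows that $[b-\eta,b]$ is a window for $\xi$. Its distance from $L$ is at most $\sigma\eta$.

(b) Otherwise, at least $2m$ intervals are occupied. So there are $m$ sizes whose pairwise ratios exceed $B$. For each of them, Proposition 2.4.4 gives a window of length at least $\epsilon\ell_j/2$, at distance at most $\ell_j/\epsilon$ from $L$.

*Step 2: most scales lie in windows.* Let $X$ be a large integer. Let $F$ be the union of the windows for $\xi$ contained in $[0,2X]$. The connected components $G$ of $F$ have integer endpoints, and their lengths satisfy $\sum|G|\le2X$.

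At most $4\sigma X$ integers outside $F$ lie within $\sigma|G|$ of some component $G$. Let $L\in[\sigma X,X]$ be any other integer outside $F$. Then case (b) holds at $L$. The component $G_j$ containing the $j$-th window satisfies
$$\frac{\epsilon\ell_j}2\le|G_j|<\frac{\ell_j}{\sigma\epsilon},\qquad\operatorname{dist}(L,G_j)\le\frac{2|G_j|}{\epsilon^2}.$$
By the choice of $B$, these $m$ components are distinct. A given component $G$ occurs for at most $4|G|/\epsilon^2$ integers $L$. So there are at most $8X/(m\epsilon^2)\le\sigma X$ such integers.

Finally, $F$ has at most $2X/\eta_0\le\sigma X$ right endpoints. We conclude that all but at most $8\sigma X$ integers $i\in[0,X)$ satisfy $a\le i<b$ for some window $[a,b]\subset[0,2X]$.

*Step 3: the cover.* Start at $i=0$, and repeat the following move until $i\ge X$. If some window $[a,b]\subset[0,2X]$ has $a\le i<b$, choose one with the largest $b$ and move to $b$. Otherwise move to $i+1$.

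By the choice of the largest $b$, the selected windows $[a_k,b_k]$ satisfy $a_{k+1}>a_k$ and $a_{k+2}>b_k$. So their total length is at most $4X$, and there are at most $4X/\eta_0$ of them. Since $\eta_0$ is large, there are at most $e^{\sigma X}$ possible sequences of selected windows.

Fix one sequence, and cover the corresponding numbers $\xi$ by intervals of length $e^{-i}$, following the moves. A move through a window $[a,b]$ multiplies the number of intervals by at most $e^{\sigma(b-a)}$. Any other move multiplies it by at most $3$. Summing over all sequences, we need at most
$$e^{\sigma X}\cdot e^{4\sigma X}\cdot3^{8\sigma X}\le e^{14\sigma X}$$
intervals of length $e^{-X}$.

Every remaining $\xi$ lies in this cover for all large $X$. So these numbers form a set of Hausdorff dimension at most $14\sigma$. ∎

# 3. Duality

We now return to approximation by algebraic numbers. The argument is that of H. Davenport and W. M. Schmidt [9]. We include the prescribed polynomial $R$ of D. Zelo [21], and we control the degree as do Y. Bugeaud and O. Teulié [6].

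**Proposition 3.1.** *Suppose that $\xi$ is not singular in degree $n$, and let $R\in\mathbb Z[T]$. Then there are infinitely many $F\in\mathbb Z[T]$, with $\deg(F-R)\le n$ and $F\equiv R\pmod4$, that have a real root $\alpha$ satisfying $|\xi-\alpha|\ll H(F)^{-n-1}$. The implied constant depends only on $\xi$, $n$ and $R$.*

*Proof.* After an integer translation, we may assume that $\xi\in[0,1]$. By (2.1) and (2.4), for some arbitrarily large $Y$ there are independent integer polynomials $P_0,\dots,P_n\in E_{n+1}$ with
$$H(P_i)\ll Y,\qquad |P_i(\xi)|\ll Y^{-n}.$$

Fix a large constant $A$, and write
$$-R(\xi)+AY(T-\xi)=\sum\theta_iP_i\qquad(\theta_i\in\mathbb R).$$
Choose $m_i\in4\mathbb Z$ with $|m_i-\theta_i|\le2$, and put $F=R+\sum m_iP_i$. Then $|F(\xi)|\ll Y^{-n}$ and $|F'(\xi)|\asymp H(F)\asymp Y$. Hence $F$ changes sign within a distance $O(Y^{-n-1})$ of $\xi$. ∎

*Proof of Theorem 1.3.3.* Let $\mathcal E$ consist of the real algebraic numbers together with the numbers that are singular in infinitely many degrees. By Theorem 1.3.2, it has Hausdorff dimension zero.

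For $\xi\notin\mathcal E$ and all large $n$, Proposition 3.1 applies. This proves (iii).

For (i), take $R=T^n+2$. For (ii), take $R=T^{n+1}+2$. By Eisenstein's criterion at $2$, each $F$ is irreducible over $\mathbb Q$ and has the same degree as $R$. In case (ii) it is also monic. Thus $\alpha$ is of the required kind, and $H(\alpha)\le H(F)$. The roots $\alpha$ tend to the transcendental number $\xi$, so infinitely many of them are distinct. ∎
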